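# Commutative forms of truncated Brown–Peterson and Johnson–Wilson spectra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that $BP\langle n\rangle$ has an $\mathbb E_\infty$ form at the prime $p$ if and only if $n\le 2$ or $(n,p)=(3,2)$. The exceptional ring comes from the Picard modular surface of $\mathbb Q(\sqrt{-7})$. By contrast, we show that Johnson–Wilson theory $E(n)$ has an $\mathbb E_\infty$ form at every height and every prime.

## 1. Introduction

The chromatic Nullstellensatz of Burklund, Schlank and Yuan [BSY] identifies the geometric points of a commutative ring spectrum at each finite height: they are Lubin–Tate theories. Each such point carries a formal disc, and one would like to know which algebraic varieties can be assembled from these discs. The basic test is whether the power series ring of Lubin and Tate can be replaced by a polynomial ring. This is the commutativity problem for the spectra $BP\langle n\rangle$ and $E(n)$.

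**Definition 1.1.** Let $R$ be a $p$-local $\mathbb E_\infty$-ring with a $p$-typical complex orientation, and let $v_i\in R_*$ be the images of the Hazewinkel generators. We call $R$ a *commutative form of $BP\langle n\rangle$* if the map $\mathbb Z_{(p)}[v_1,\dots,v_n]\to R_*$ is an isomorphism. We call it a *commutative form of $E(n)$* if this map identifies $R_*$ with $\mathbb Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]$.

The orientation is not required to be an $\mathbb E_\infty$-map.

**Theorem A.** *A commutative form of $BP\langle n\rangle$ exists at $p$ if and only if $p^{n-1}\le 2p+1$, that is, if and only if $n\le 2$ or $(n,p)=(3,2)$.*

In particular, the $2$-local sequence $\mathbb Z,\ \mathrm{ku},\ \mathrm{tmf}_1(3)$ has exactly one further term. The obstruction disappears in the periodic setting.

**Theorem B.** *A commutative form of $E(n)$ exists for every $n$ and every $p$.*

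### 1.1. Earlier work

The cases $n\le 1$ are classical. Commutative forms of $BP\langle2\rangle$ were constructed by Lawson and Naumann at $p=2$ [LN], and by Hill and Lawson at $p=3$ [HL], using modular and Shimura curves. Lawson [La2] and Senger [Se] excluded $n\ge4$ using secondary operations. Hahn and Wilson constructed $\mathbb E_3$ forms at all heights in their work on redshift [HW].

Theorem A settles the remaining cases, at heights $2$ and $3$. Its proof also recovers the cases $n\ge4$ using only primary operations. Theorem B completes a construction of Lawson [La1], who realized the completion of $E(n)$ at $(p,v_1)$.

**Remark 1.2.** All forms of $BP\langle n\rangle$ have the same underlying $p$-complete spectrum [AL], but their multiplications differ. Our existence statements concern suitably chosen forms. They make no claim about the particular quotients of $BP$ by Hazewinkel or Araki generators, which can fail even to be homotopy commutative [St].

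### 1.2. The proof

All four arguments concern the power operation on a coordinate.

- For the obstruction, we localize at height $n-1$. Power operations give a self-map of a disc of degree $p^{n-1}$ with many different factorizations. As in Ritt's theory of polynomial decompositions, these constrain its monodromy. Counting critical points gives the inequality in Theorem A.
- At height $2$, we need a coordinate whose polynomial ring is preserved by the $K(1)$-local operation $\theta$. This is the criterion of [LN]. We find the coordinate by successive approximation.
- At $(3,2)$, we start from topological automorphic forms [BL]. A mass computation reveals the weighted projective plane $\mathbb P(1,3,7)$, once one wild involution has been divided out. The use of a quotient of a Shimura variety follows [HL].
- For $E(n)$, we carry out the successive approximation in several variables.

### 1.3. Organization of the paper

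In §2 we collect what we need about power operations and $K(1)$-local gluing. Theorem A is the conjunction of Theorems 3.1, 4.1 and 5.1. Theorem B is proved in §6.

### Conventions

1. A commutative algebra is an $\mathbb E_\infty$-ring.
2. It is *sparse* if its homotopy is $p$-local, torsion-free and concentrated in degrees divisible by $2p-2$. *Weight* means degree divided by $2p-2$. Thus $v_i$ has weight $e_i=(p^i-1)/(p-1)$.
3. We write $I_j=(p,v_1,\dots,v_{j-1})$, and $\mathbb Z_p\langle x\rangle$ for the $p$-completion of $\mathbb Z[x]$. Graded rings are completed degreewise.
4. On $\pi_0$ of a $K(1)$-local commutative algebra, $\psi(a)=a^p+p\theta(a)$ is the canonical Frobenius lift.

## 2. Power operations and the ordinary locus

The goal of this section is Proposition 2.3, which reduces the construction of $BP\langle n\rangle$ to that of its completion along $(p,v_1)$.

### 2.1. The total power operation

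Let $R$ be sparse, with $p$-typical orientation $t$, and put $y=t^{p-1}$. Then $[p](t)=t\,g(y)$, where $g(y)=p+(\text{unit})v_1y+\cdots$. The total power operation for $C_p$, taken modulo transfers, is a ring homomorphism
$$P\colon R_*\to R_*[[y]]/g(y).$$
It multiplies weights by $p$ and satisfies $P(a)\equiv a^p \pmod y$. If $R$ is $K(1)$-local, the target is $R_*$, and $P=\psi$ on $\pi_0$.

**Lemma 2.1.** *Let $n\ge2$. Suppose that $p,v_1,\dots,v_{n-1}$ is regular in $R_*$, with quotient $\mathbb F_p[v_n]$ or $\mathbb F_p[v_n^{\pm1}]$. Then*
$$P(v_{n-1})\equiv c\,v_ny \pmod{I_n,\ y^2}\qquad\text{for some } c\in\mathbb F_p^\times .$$

*Proof.* For degree reasons, the congruence holds with some $c\in\mathbb F_p$, and $P(v_i)\equiv0$ for $i<n-1$. By [BSY, Corollary 5.2], $R$ maps to a Lubin–Tate theory $E$ of height $n$, with residue field $k$ say. By [BSY, §3.4], the map
$$P\colon E_0\to E^0(B\Sigma_p)/(\mathrm{tr},\mathfrak m)=k[y]/y^{e_n}$$
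is surjective. If $c=0$, its reduction modulo $y^2$ would kill $\mathfrak m$, and so would have a field as image. This contradicts surjectivity. ∎

### 2.2. Realizing Frobenius lifts

Let $L=KU_p^{h\mu_{p-1}}$, with its action of the pro-$p$ group $U=\mathbb Z_p^\times/\mu_{p-1}$. Write $L_0S=\pi_0L_{K(1)}(L\otimes S)$. An *Igusa extension* of a $p$-complete ring is the $p$-completion of a pro-Galois extension with group $U$. If $S$ is sparse and $K(1)$-local, then $L_0S$ is the Igusa extension of $\pi_0S$ that trivializes the formal group.

The following lemma uses the cell-attachment method of [Hop].

**Lemma 2.2.** *Let $S$ be a $K(1)$-local commutative algebra with $\pi_0S$ $p$-adically separated. Let $A=\mathbb Z_p\langle x_1,\dots,x_d\rangle\subset\pi_0S$ be closed under $\theta$, where some of the $x_i$ may be inverted. Let $V$ be an Igusa extension of $A$ with an equivariant $A$-algebra map $V\to L_0S$. Then there is a map $S_A\to S$ from a sparse $K(1)$-local commutative algebra with*
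$$\pi_*S_A=(L_*\otimes V)^U,\qquad \pi_*S_A/p=(A/p)[v_1^{\pm1}].$$

*Proof.* We work $K(1)$-locally. Let $F$ be the free commutative algebra on the $x_i$, with the appropriate variables inverted. By McClure's theorem, $L_0F$ is obtained from $A$ by freely adjoining the $\theta^jx_i$, $j\ge1$.

Write $\theta x_i=f_i(x)$ in $A$, and let $T$ be obtained from $F$ by attaching commutative cells along the classes $r_i=\theta x_i-f_i(x)$. The map $F\to S$ extends to $T$. The element $\theta^jr_i$ differs from $\theta^{j+1}x_i$ by an expression in lower iterates. So the $\theta^jr_i$ are another system of free generators of $L_0F$ over $A$, and $L_*T=L_*\otimes A$.

Choose a dense subgroup $U_0\subset U$, isomorphic to $\mathbb Z$ for odd $p$ and to $\mathbb Z/2\times\mathbb Z$ for $p=2$. By étale rigidity [Lu1, §7.5], $V$ lifts to an $L\otimes T$-algebra $T_V$ with a compatible $U_0$-action and an equivariant map $T_V\to L\otimes S$. Put $S_A=T_V^{hU_0}$. It maps to $(L\otimes S)^{hU_0}=S$.

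Finally, $H^*(U_0;V/p)=H^*_{\mathrm{cts}}(U;V/p)$ is $A/p$, concentrated in degree zero. This gives the homotopy groups. ∎

### 2.3. Gluing

Let $\hat R=R'\times_{R'''}R''$ be a pullback of sparse $(p,v_1)$-complete commutative algebras in which $p,v_1$ is a regular sequence. We allow $R''=R'''=0$. Consider the two-term complex
$$\mathcal K=\big[\,R'_*/p\oplus R''_*/p\to R'''_*/p\,\big].$$

**Proposition 2.3.** *Let $\Lambda=\mathbb F_p[w_1,\dots,w_n]$, with $w_i$ of weight $e_i$. Assume the following.*

1. *$K(n)_*\hat R\ne0$.*
2. *There is a graded ring map $\Lambda\to H^0\mathcal K$, with $w_1\mapsto v_1$, such that $\Lambda/w_1\to\mathcal K/v_1$ is a quasi-isomorphism in weights $\ge0$.*
3. *The classes $w_i/w_1^{e_i}$ lift to $x_i\in\pi_0L_{K(1)}\hat R$ in such a way that $A=\mathbb Z_p\langle x_2,\dots,x_n\rangle$ is closed under $\theta$.*

*Then a commutative form of $BP\langle n\rangle$ exists.*

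*Proof.* Filtering by pole order, (2) shows that
$$\Lambda\longrightarrow \Lambda[w_1^{-1}]\oplus\mathcal K\longrightarrow\mathcal K[v_1^{-1}]\tag{2.1}$$
is a fiber sequence in weights $\ge-1$. In weight $-1$, it says that $A/p\oplus(v_1\mathcal K)_0\to\mathcal K[v_1^{-1}]_0$ is a quasi-isomorphism.

Frobenius is topologically nilpotent on $(v_1\mathcal K)_0$. By Artin–Schreier theory, $A/p$ therefore has the same étale cohomology with $\mathbb Z/p$ coefficients as the diagram of rings defining $\mathcal K[v_1^{-1}]_0$. The same then holds with coefficients in any finite abelian $p$-group. Hence the Igusa extensions attached to $R',R'',R'''$ are compatibly induced from one Igusa extension of $A$.

Lemma 2.2 now supplies $S_A\to L_{K(1)}\hat R$. Put
$$R=\tau_{\ge0}\big(S_A\times_{L_{K(1)}\hat R}\hat R\big).$$
By (2.1), the mod $p$ homotopy of the pullback is $\Lambda$ in degrees $\ge-3$. So $R_*$ is a polynomial ring over $\mathbb Z_p$ on lifts of the $w_i$.

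Choose a $p$-typical orientation of $R$. Inductively, $v_i$ is a scalar multiple of $w_i$ modulo $I_i$. The scalar is nonzero, because $R$ maps to a Lubin–Tate theory of height $n$ by (1) and [BSY, Corollary 5.2]. Thus $R_*=\mathbb Z_p[v_1,\dots,v_n]$.

To obtain a $p$-local form, pull back $R\to R[1/p]$ along the map from the free rational commutative algebra $\mathbb Q[v_1,\dots,v_n]$. ∎

## 3. The obstruction

**Theorem 3.1.** *If $n\ge3$ and $R$ is a commutative form of $BP\langle n\rangle$, then $p^{n-1}\le2p+1$.*

Throughout this section, put $h=n-1$, $e=e_h$, $k=\mathbb F_{p^h}$ and $\mu=k^\times$.

### 3.1. A family of discs

Let $\mathbb G$ be the formal group over $\mathbb Z_p$ obtained from $R_*$ by sending $v_h$ to $1$ and the other generators to $0$. By homogeneity, $\mu$ acts on $\mathbb G_{W(k)}$ by $t\mapsto\zeta t$. Let $E$ be the Lubin–Tate theory of $\mathbb G_k$. Choose a $\mu$-eigenvector $u\in\pi_2E$ with $u^{p^h-1}\equiv v_h \pmod{\mathfrak m}$.

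In $L_{K(h)}(E\otimes R)$, the class $v_h\in R_*$ has a unique $(p^h-1)$st root $\beta\equiv u \pmod{\mathfrak m}$. Put
$$x=v_n\beta^{1-p^n}\ \in\ \widetilde A:=\pi_0L_{K(h)}(E\otimes R).$$
The ring $\widetilde A$ is flat over $E_0$. Its reduction $\widetilde A/\mathfrak m$ is ind-étale over $k[x]$, because it classifies strict isomorphisms between formal groups of height $h$. The identity isomorphism defines a $\mu$-fixed point $\xi$ over $x=0$, and the completion of $\widetilde A$ at $\xi$ is $E_0[[x]]$. Since $p^n-1\equiv p-1\pmod{p^h-1}$, the group $\mu$ acts on $x$ through a character of order $e$.

Let $\mathcal O$ be a finite extension of $W(k)$, and let $f$ be an isogeny over $\mathcal O$ deforming a power of the Frobenius of $\mathbb G_k$. By [AHS] and [Re], power operations attach to $f$ a map between the corresponding base changes of $\widetilde A$. These maps respect composition and reduce to relative Frobenius maps. In particular, they pass to the completions at $\xi$. We obtain power series
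$$f_*(x)\in\mathcal O[[x]],\qquad f_*(x)\equiv x^{\deg f}\pmod{\mathfrak m_{\mathcal O}}.$$
If $\deg f=p$, then $f_*(x)$ is the specialization of $P(x)$ at the root $y_f\neq0$ of $g$ corresponding to $\ker f$.

**Lemma 3.2.** *If $\deg f=p$, then $f_*(x)=x^p+y_fD_f(x)$ with $D_f\equiv c'-cx^{p+1}\pmod{\mathfrak m_{\mathcal O}}$. Here $c\in\mathbb F_p^\times$ and $c'\in\mathbb F_p$ do not depend on $f$. Consequently $y_f^{-1}\,df_*/dx$ is integral and reduces to $-cx^p$.*

*Proof.* Work modulo $(I_h,y^2)$. Lemma 2.1 and a comparison of degrees give
$$P(v_h)=v_h^p+cv_ny,\qquad P(v_n)=v_n^p+c'v_h^{a}y$$
for a suitable $a$, with $c'=0$ unless $h=2$. Now substitute into $P(x)=P(v_n)P(\beta)^{1-p^n}$, using $P(\beta)^{p^h-1}=P(v_h)$. Once $y$ is normalized to degree zero, the result is $P(x)=x^p+y(c'-cx^{p+1})$.

For the last assertion, the equation $g(y_f)=0$ shows that $p/y_f\in\mathfrak m_{\mathcal O}$. ∎

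### 3.2. Monodromy

Take $\mathcal O$ large enough to split $\mathbb G[p]$. Let $\Psi(x)$ be the series attached to $\mathbb G\to\mathbb G/\mathbb G[p]$. It is a self-map of the open unit disc of degree $p^h$.

**Lemma 3.3.** *The fiber over any critical value of $\Psi$ contains at least $(p^h-1)/2$ critical points, counted with multiplicity.*

*Proof.* There are $e$ subgroups $H\subset\mathbb G$ of order $p$, and $\Psi$ factors through each of the corresponding series $f_H$. Each field $M_H=\operatorname{Frac}\mathcal O[[f_H]]$ has index $p$ in $M=\operatorname{Frac}\mathcal O[[x]]$.

We claim that these fields are distinct. The nonzero points of $\mathbb G[p]$ form one $\mu$-orbit, so for $H'\ne H$ the ratio $y_{H'}/y_H$ reduces to some $\lambda\ne1$. Hence $(f_{H'}-f_H)/y_H$ reduces to $(\lambda-1)(c'-cx^{p+1})$. If $M_{H'}=M_H$, this element would lie in $\mathcal O[[f_H]]$ by normality. Its reduction would then lie in $(\mathcal O/\mathfrak m_{\mathcal O})[[x^p]]$, which is false.

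Let $\Phi$ be the geometric generic fiber of $\Psi$, a set with $p^h$ elements. Each $H$ partitions $\Phi$ into subsets of size $p$, which we call lines. Since $M_HM_{H'}=M$, distinct lines meet in at most one point. Since $e(p-1)=p^h-1$, any two points lie on a line.

The monodromy group preserves each partition. Suppose that one of its elements fixes two points $a\neq b$. A point $z$ off the line $ab$ is the intersection of the invariant lines $az$ and $bz$, so it is fixed. Repeating the argument with $a$ and $z$ shows that every point is fixed.

Thus a nontrivial element has at most one fixed point, and so at most $1+(p^h-1)/2$ cycles. Apply this to a generator of an inertia group, which is cyclic because we are in characteristic zero. ∎

*Proof of Theorem 3.1.* Factor $\Psi$ into $h$ maps of degree $p$. By Lemma 3.2 and the chain rule, $\Psi$ has exactly $p+p^2+\dots+p^h=pe$ critical points, counted with multiplicity. At most $p^h-1$ of them lie over $0$, so there is a nonzero critical value.

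The map $\Psi$ is $\mu$-equivariant, because $\mu$ acts by maps of commutative algebras and preserves both $\mathbb G$ and $\mathbb G[p]$. Hence there are at least $e$ nonzero critical values. Lemma 3.3 gives $e(p^h-1)/2\le pe$. ∎

## 4. Height two

**Theorem 4.1.** *A commutative form of $BP\langle2\rangle$ exists at every prime.*

Let $\hat R$ be the homotopy fixed points of the height $2$ Honda Lubin–Tate theory under $\mathbb F_{p^2}^\times\rtimes\mathrm{Gal}$. Then $\hat R_*=\mathbb Z[v_1,v_2^{\pm1}]^\wedge_{(p,v_1)}$. Put
$$x=v_2/v_1^{p+1},\qquad a=x^{-1},\qquad b=px,$$
so that $B=\pi_0L_{K(1)}\hat R=\mathbb Z_p((a))^\wedge_p$.

Inside $B$ lies the regular local ring $\mathcal O=\mathbb Z_p[[a,b]]/(ab-p)$, with maximal ideal $\mathfrak n=(a,b)$. It satisfies $\mathcal O\cap pB=b\mathcal O$. Each element of $\mathcal O$ has a unique expansion
$$\sum_{j\ge0}\alpha_ja^j+\sum_{j>0}\beta_jb^j,\qquad \alpha_j,\beta_j\in\mathbb Z_p,$$
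and membership in $\mathfrak n^m$ can be checked term by term.

**Lemma 4.2.** *We have $\psi(x)=x^p(1+b\varepsilon)$ with $\varepsilon\in\mathcal O^\times$.*

*Proof.* Set $v_1=1$. An element of weight $w$ then lies in $x^{\lfloor w/(p+1)\rfloor}\mathbb Z_p[[a]]$. Substituting $y=pz$ in $g(y)=0$ and applying Hensel's lemma gives $z\in\mathcal O^\times$.

The coefficient of $y^m$ has weight $p+m$ in $P(v_1)$, and weight $p(p+1)+m$ in $P(v_2)$. Together with Lemma 2.1, this gives
$$P(v_1)\equiv1+czb,\qquad x^{-p}P(v_2)\equiv1\pmod{b\mathfrak n}.$$
The claim follows from $\psi(x)=P(v_2)/P(v_1)^{p+1}$. ∎

*Proof of Theorem 4.1.* Expand $\varepsilon$ as above, and call $\tau=\sum_{j\ge p+2}\alpha_ja^j$ its *tail*. Since $\theta(x)=x^{p+1}\varepsilon$, the ring $\mathbb Z_p\langle x\rangle$ is closed under $\theta$ if $\tau=0$. We will arrange this by changing $x$.

Suppose that $\tau\in\mathfrak n^m$, where $m\ge p+2$. Put $\gamma=\tau/\alpha_0$ and $x'=x(1+\gamma)$. The coordinate $x'$ defines the same ring $\mathcal O$. Define $\varepsilon'$ by
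$$1+b(1+\gamma)\varepsilon'=\frac{\psi(x')}{x'^p}=(1+b\varepsilon)\,\frac{1+\psi(\gamma)}{(1+\gamma)^p}.$$

We have $\psi(a)\in a^p\mathcal O$, and $a^{p+2}$ divides $\gamma$. Hence $\psi(\gamma)\in\mathfrak n^{m+2}$. Also $(1+\gamma)^p-1\in\mathfrak n^{m+2}$. The difference $1+\psi(\gamma)-(1+\gamma)^p$ lies in $pB$, so it lies in $b\mathfrak n^{m+1}$. Therefore
$$\varepsilon'\equiv\varepsilon/(1+\gamma)\equiv\varepsilon-\tau\pmod{\mathfrak n^{m+1}}.$$
Re-expanding in terms of $x'$ changes nothing modulo $\mathfrak n^{m+1}$. So $\varepsilon'$ is a unit whose tail lies in $\mathfrak n^{m+1}$.

Iterating, the coordinates converge to some $x(1+\gamma_\infty)$ with zero tail, where $\gamma_\infty\in a\mathbb Z_p[[a]]\subset\pi_0\hat R$. Now apply Proposition 2.3 with $w_2=v_2(1+\gamma_\infty)$. Hypothesis (2) holds because $\mathcal K/v_1=\mathbb F_p[v_2^{\pm1}]$. ∎

## 5. The exceptional ring

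**Theorem 5.1.** *A commutative form of $BP\langle3\rangle$ exists at $p=2$.*

### 5.1. A Picard modular surface

The prime $2$ splits in $F=\mathbb Q(\sqrt{-7})$. Let $\mathcal S$ be the moduli stack over $\mathbb Z_2$ of principally polarized abelian threefolds $A$ with a compatible $\mathcal O_F$-action of signature $(1,2)$. Then $A[2^\infty]=G\times G^\vee$, where $G$ has dimension $1$ and height $3$. Let $\omega$ be the cotangent line of $G$, and let $C=\{2=v_1=0\}$ be the non-ordinary locus. We use three standard facts.

- The stack $\mathcal S$ is smooth, separated and Deligne–Mumford, of relative dimension $2$. The group $G$ is a universal deformation at each point of characteristic $2$ [BL]. So $C$ is smooth, and $v_2\in H^0(C,\omega^3)$ has simple zeros at the points of height $3$. The Kodaira–Spencer isomorphism identifies the canonical bundle of $\mathcal S_{\mathbb F_2}$ with $\omega^3$, and hence that of $C$ with $\omega^4$.
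- The stack $\mathcal S$ has a smooth toroidal compactification over $\mathbb Z_2$ [Lar, Lan]. The bundle $\omega$ extends to it, and $v_1$ is invertible along the boundary. So $C$ is proper. The bundle $\omega$ is ample on $C$, because its square is the Hodge bundle.
- There is a single unimodular Hermitian $\mathcal O_F$-lattice of this signature. So $\mathcal S(\mathbb C)$ is the quotient of the ball by $\{\pm1\}\times SU(2,1;\mathcal O_F)$. By Holzapfel's formula [Hol], the second factor has Euler characteristic
$$\frac{7^{5/2}}{32\pi^3}L(3,\chi_{-7})=\frac17.$$

Hirzebruch–Mumford proportionality [Mu] now gives $9\,c_1(\omega)^2=3/14$ on the compactification. Computing the same number on the special fiber, we find
$$\deg(\omega|_C)=1/42.\tag{5.1}$$

### 5.2. The non-ordinary curve

**Proposition 5.2.** *The curve $C$ is geometrically connected, with generic stabilizer $\{\pm1\}$ and coarse space of genus $0$. Exactly two geometric points have larger stabilizer:*

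- *the unique point $s$ of height $3$, with group $\{\pm1\}\times C_7$;*
- *a point $o$ of height $2$, with group $\{\pm1\}\times\langle\sigma\rangle\times C_3$.*

*Here $\sigma$ acts by $1$ on the formal part of $G$ and by $-1$ on its étale part. The groups $C_7$ and $C_3$ act faithfully on $\omega$.*

*Proof.* By (5.1), the points of height $3$ have total mass $\sum1/|\mathrm{Aut}|=1/14$. Each of these automorphism groups embeds in a division algebra of degree $3$ over $\mathbb Q_2$. That algebra has no quadratic subfield and has residue field $\mathbb F_8$, so the group has order dividing $14$. Hence there is exactly one such point $s$, and its group has order $14$.

Every geometric component of $C$ contains a zero of $v_2$, so $C$ is geometrically connected. Since $C_7$ acts faithfully on the tangent line at $s$, the generic stabilizer is $\{\pm1\}$.

At a point of height $2$ we have $G=\hat G\times\mathbb Q_2/\mathbb Z_2$. The stabilizer is $\{\pm1\}\times\Gamma$, where $\Gamma\subset\operatorname{Aut}\hat G$ acts trivially on the étale part. The formal neighborhood of the point in $C$ is $\operatorname{Ext}(\mathbb Q_2/\mathbb Z_2,\hat G)=\hat G$, with its natural action. So the exponent of the different is
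$$d_\Gamma=\sum_{1\neq\gamma\in\Gamma}\deg(\gamma-1).$$
After dividing out $\{\pm1\}$, the Riemann–Hurwitz formula reads
$$\frac4{21}=2g-2+\frac67+\sum\frac{d_\Gamma}{|\Gamma|}.$$
It follows that $g=0$ and $\sum d_\Gamma/|\Gamma|=4/3$.

Next we exhibit a point with $-1\in\Gamma$. Let $E_1$ be a supersingular elliptic curve over $\overline{\mathbb F}_2$. The trace form polarizes $E_1\otimes\mathcal O_F$, with kernel $E_1[7]$. Dividing by a subgroup of order $7$ in this kernel gives a principally polarized $\mathcal O_F$-surface $A_1$ of signature $(1,1)$. Let $o$ be the product of $A_1$ with an elliptic curve with complex multiplication by $\mathcal O_F$, of signature $(0,1)$. At $o$, the group $\Gamma=\operatorname{Aut}(A_1)$ contains $-1$.

By [He], the possibilities for $\Gamma$ are $C_2$, $C_4$, $Q_8$, $C_6$ and $SL_2(\mathbb F_3)$. The degree of $\gamma-1$ is $4$ if $\gamma=-1$, is $2$ if $\gamma$ has order $4$, and is $1$ otherwise. So the first three groups would contribute $2$ to the sum, which is too much, while the last two contribute $4/3$. In particular, there are no further special points.

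Finally, $\Gamma$ preserves a unimodular Hermitian form on the $7$-adic Tate module of $A_1$. Reduction modulo $\sqrt{-7}$ has pro-$7$ kernel, so it embeds $\Gamma$ in an orthogonal group $O_2(\mathbb F_7)$. That group is dihedral and does not contain $Q_8$. Thus $\Gamma=C_6$. ∎

Both $s$ and $o$ are rational over $\mathbb F_2$. Let $\pi\colon C\to\mathbb P^1_{\mathbb F_2}$ be the coarse space. The characters of the stabilizers that are nontrivial on $-1$ and trivial on $\sigma$ form a section of $R^1\pi_*\mathbb Z/2$. Since $H^2(\mathbb P^1_{\mathbb F_2};\mathbb Z/2)=0$, this section comes from an étale double cover $C'\to C$. The only nontrivial stabilizers of $C'$ are $C_7$ at $s$ and $\langle\sigma\rangle\times C_3$ at $o$.

Let $\mathfrak S'$ be the corresponding cover of the completion of $\mathcal S$ along $C$. Choose an $\mathbb F_2$-point of $C'$ at $o$. After twisting $G$ by an unramified character, we may assume that its étale part at this point is constant.

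Let $E$ be the Lubin–Tate theory of $\hat G_o$ over $\mathbb F_4$, with its action of $Q=C_3\rtimes\mathrm{Gal}(\mathbb F_4/\mathbb F_2)$. The completion of $\mathfrak S'$ at $o$ is
$$[\operatorname{Spf}E_0[[t]]/(\langle\sigma\rangle\times Q)],\qquad\sigma(t)=[-1](t).$$
The $\sigma$-invariants are $E_0[[x]]$, where $x=t\cdot\sigma(t)$.

### 5.3. A weighted projective plane

Let $X$ be the relative coarse space [AOV] of the map $\omega^2\colon\mathcal S\to B\mathbb G_m$. Let $\mathfrak X$ be its completion along the image of $C$. The map $\mathfrak S'\to\mathfrak X$ is an isomorphism away from $o$, and the completion of $\mathfrak X$ at $o$ is $[\operatorname{Spf}E_0[[x]]/Q]$. So $\mathfrak X$ is smooth and tame, and both $\omega$ and the Hasse invariant $v_1$ descend to it.

The curve $\bar C=\{2=v_1=0\}\subset\mathfrak X$ has genus $0$ and stabilizers $C_3$ and $C_7$. On it, $\omega$ has degree $1/21$. Hence $\omega^3=\mathcal O(s)$ and $\omega^7=\mathcal O(o)$. The corresponding sections identify $(\bar C,\omega)$ with the weighted projective line $(\mathbb P(3,7),\mathcal O(1))$.

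**Proposition 5.3.** *There is a line bundle $\mathcal L$ on $\mathfrak X$, isomorphic to $\omega$ modulo $2$, such that*
$$\bigoplus_{k\ge0}H^0(\mathfrak X,\mathcal L^k)=\mathbb Z_2[w_1,w_2,w_3],\qquad \bigoplus_{k\ge0}H^0(\mathfrak X_{\mathbb F_2},\omega^k)=\mathbb F_2[w_1,w_2,w_3].$$
*The generators have weights $1,3,7$, and $w_1$ lifts $v_1$.*

*Proof.* Let $d_k=\sum_{j\le k}h^0(\bar C,\omega^j)$. This is the dimension in weight $k$ of the polynomial ring in the statement. Filtering by powers of $v_1$ gives
$$h^0(\mathfrak X_{\mathbb F_2},\omega^k)\le d_k.\tag{5.2}$$
We will produce $d_k$ independent sections in characteristic zero.

The normal bundle of $\bar C$ in the special fiber is $\omega$, and $H^1(\bar C,\omega)=0$. So $\bar C$ lifts to a flat formal divisor. By Grothendieck's existence theorem, this comes from a divisor $D\subset X$, smooth and proper over $\mathbb Z_2$. Put $\mathcal L=\mathcal O(D)$.

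The groups $C_3$ and $C_7$ have isolated fixed points in the fibers of $X$. Choose a smooth connected open neighborhood $X^\circ$ of $D$ with no other orbifold points. Compactify its generic fiber to a smooth proper orbifold surface $Y$.

The curve $D_{\mathbb Q_2}\subset Y$ is rational, with self-intersection $1/21$. The Albanese map contracts it, and so is constant by the Hodge index theorem. Quotient singularities are rational, so $H^1(Y,\mathcal O)=0$.

For $j\ge0$ we have $H^1(\bar C,\omega^j)=0$. Hence $\mathcal L^j|_{D_{\mathbb Q_2}}$ has no $H^1$, and has the same $h^0$ as $\omega^j|_{\bar C}$. The sequences
$$0\to\mathcal L^{j-1}\to\mathcal L^j\to\mathcal L^j|_{D_{\mathbb Q_2}}\to0$$
now give $h^0(Y,\mathcal L^k)=d_k$.

After clearing denominators, these sections extend over $X^\circ$, and they remain independent on $\mathfrak X$. On the other hand, $H^0(\mathfrak X,\mathcal L^k)$ is torsion-free and $2$-complete, and its reduction embeds in $H^0(\mathfrak X_{\mathbb F_2},\omega^k)$. So equality holds in (5.2), and every section on $\bar C$ lifts to $\mathfrak X$. Take $w_1$ to be the equation of $D$, and $w_2,w_3$ to be lifts of the coordinates on $\mathbb P(3,7)$. ∎

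### 5.4. Dividing by the involution

We use Lurie's theorem in the following form ([BL, Theorem 8.1.4], [Lu2, §§3 and 6]). Let $R_0$ be an $F$-finite noetherian $\mathbb F_p$-algebra with a nonstationary one-dimensional $p$-divisible group. There is then a functorial even, weakly periodic commutative algebra $O(R_0)$ whose $\pi_0$ is the universal deformation ring.

This applies to the étale charts of $C'$, to their complete local rings, and to the fraction fields of those rings.

*Proof of Theorem 5.1.* Let $R'$ be the limit of $O(-)$ over the affine étale charts of $C'\smallsetminus o$. This stack is tame with affine coarse space, so $R'$ is even and $\pi_{2k}R'=H^0(\mathfrak X\smallsetminus o,\omega^k)$. Put
$$\kappa=\mathbb F_4((t))^{\langle\sigma\rangle\times Q},\qquad R'''=O(\kappa).$$
There is a restriction map $R'\to R'''$. It remains to realize the completion of $\mathfrak X$ at $o$, together with a map to $R'''$.

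Let $T$ be the circle group. Over $E^{BT}$, the Quillen formal group has a tautological point. Its Kummer class is an extension of $\mathbb Q_2/\mathbb Z_2$ by the Quillen $2$-divisible group. This extension is oriented, and on $\pi_0$ it is the universal deformation of $G_o$. The universal property of $O$ therefore gives an equivalence
$$O(\mathbb F_4[[t]])\simeq E^{BT}.$$
The construction is natural in $E$ and $T$. So the equivalence respects $Q$ and identifies $\sigma$ with inversion on $T$.

Since $H^2(\kappa;\mathbb Z/2)=0$, the field $\mathbb F_4((t))$ lies in a Galois extension $\kappa'$ of $\kappa$ with group $C_4\times Q$, where $C_4$ surjects onto $\langle\sigma\rangle$. There is a homomorphism $T\rtimes C_4\to SU(2)$ onto the normalizer of the maximal torus. We obtain maps
$$R'':=\big(E^{BSU(2)}\big)^{hQ}\longrightarrow\big(E^{BT}\big)^{h(C_4\times Q)}\longrightarrow O(\kappa')^{h(C_4\times Q)}=R'''.$$
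We have $R''_*=E_*[[x]]^Q$, and the composite induces the evident inclusion on homotopy.

Now apply Proposition 2.3 to $\hat R=R'\times_{R'''}R''$. Hypothesis (1) holds because of the point $s$. By formal gluing at $o$, the weight $k$ part of $\mathcal K$ computes $R\Gamma(\mathfrak X_{\mathbb F_2},\omega^k)$. So (2) follows from Proposition 5.3 and the cohomology of $\mathbb P(3,7)$.

For (3), the ring $\pi_0L_{K(1)}\hat R$ is torsion-free and $2$-complete, and it contains $x_2=w_2/w_1^3$ and $x_3=w_3/w_1^7$. Its reduction modulo $2$ embeds in $H^0(\mathcal K[v_1^{-1}])_0=\mathbb F_2[x_2,x_3]$. Hence it is equal to $\mathbb Z_2\langle x_2,x_3\rangle$, which is therefore closed under $\theta$. ∎

## 6. Johnson–Wilson theories

In this section we prove Theorem B. We may assume $n\ge2$. Put
$$\hat A=\mathbb Z[u_1,\dots,u_{n-1}]^\wedge_{(p,u_1)},\qquad u=u_1,\qquad B=\hat A[u^{-1}]^\wedge_p .$$
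Grade these rings by $\mathbb Z/(p^n-1)$, with $u_i$ in degree $p^i-1$. All choices below are made homogeneously.

**Theorem 6.1** (Lawson [La1]). *There is a $\mu_{p^n-1}$-equivariant $p$-divisible group $G$ over $\hat A$, of dimension $1$ and height $n$, whose Kodaira–Spencer map is an isomorphism. Its formal group has Hazewinkel parameters $u_1,\dots,u_{n-1},1,0,0,\dots$.*

Explicitly, its display has a basis $\gamma_1,\dots,\gamma_n$ with
$$F\gamma_1=[u_1]\gamma_1+\gamma_2,\qquad V^{-1}\gamma_i=[u_i]\gamma_1+\gamma_{i+1}\ \ (1<i<n),\qquad V^{-1}\gamma_n=\gamma_1 .$$
Lurie's theorem gives an even periodic commutative algebra with $\pi_0=\hat A$, and hence a Frobenius lift $\psi$ on $B$ that multiplies degrees by $p$. Descending along $\mu_{p^n-1}$ gives a commutative algebra $\hat R$ with
$$\hat R_*=\mathbb Z[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge_{(p,v_1)}.$$

### 6.1. Making the Frobenius algebraic

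**Lemma 6.2.** *We have $\psi(u_i)\in u_i^p+pu^{-2}\hat A[[pu^{-2}]]$. The matrix $J=p^{-1}(\partial\psi(u_i)/\partial u_j)$ is invertible over $B$.*

*Proof.* By Hensel's lemma, the root of $g(y)$ in $B$ lies in $pu^{-1}\hat A[[pu^{-2}]]$. This gives the first claim.

The group $G$ lifts to a spectral $p$-divisible group. Applying $\psi$ to the coordinate rings of its $K(1)$-localized torsion subgroups gives a homomorphism $G_B\to\psi^*G_B$ lifting Frobenius.

Consider the induced horizontal map on the Dieudonné crystal $\mathbb D$. Since $G_B$ is ordinary, this map is $p$ times an isomorphism on the Hodge line $\omega$, and an isomorphism on $\mathbb D/\omega$. The Kodaira–Spencer isomorphism $\omega\otimes(\mathbb D/\omega)^\vee\cong\Omega^1_B$ then shows that $d\psi$ is $p$ times an isomorphism. ∎

**Proposition 6.3.** *For every $r$, there are coordinates $u_i'\equiv u_i\pmod{u^r}$ on $\hat A$ such that $\mathbb Z_p\langle u_1'^{\pm1},u_2',\dots,u_{n-1}'\rangle\subset B$ is closed under $\theta$.*

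*Proof.* Choose a multiple $c$ of $p^n-1$ and a matrix $H$ over $\hat A$ with $JH\equiv u^c\pmod p$. Choose integers $M>c+p+5$ and $N>M+2c+2+r$. For $b=\sum b_ju^j\in B$, with $b_j\in\mathbb Z_p\langle u_2,\dots,u_{n-1}\rangle$, put
$$\nu(b)=\inf_j\,\big(M\operatorname{ord}_p(b_j)+j\big).$$
Write $\mathbf u=(u_i)$ and $\psi(\mathbf u)=f(\mathbf u)$. Lemma 6.2 gives
$$\nu(f_1)=p,\qquad\nu(f)\ge0,\qquad\nu(JH-u^c)>c.\tag{6.1}$$

The terms of $f$ of degree at least $N$ in $u$ are divisible by $p$. Call their sum $p\tau$. If $\tau\neq0$, let $m=\nu(\tau)\ge N$, and set
$$\eta=u^{-c}H\tau\in u^{N-c}\hat A^{n-1},\qquad\mathbf u'=\mathbf u+\eta .$$
This substitution preserves $\nu$. By (6.1), we have the following estimates:

- $\nu(\psi(\eta))\ge(m-c)+(N-c)>M+m$;
- $\nu\big(f(\mathbf u')-f(\mathbf u)-pJ\eta\big)\ge2(m-c-1)>M+m$;
- $\nu\big(pJ\eta-p\tau(\mathbf u')\big)>M+m$.

Hence $\psi(\mathbf u')=f(\mathbf u)+\psi(\eta)$ agrees with $(f-p\tau)(\mathbf u')$ up to terms with $\nu>M+m$. In the new coordinates, therefore, $\nu(\tau)>m$. The series $f$ has changed by terms with $\nu\ge M+m$, so (6.1) still holds with the same series $H$.

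Iterating, the coordinates converge in $\hat A$. In the limit, $f$ has no terms of degree $N$ or more in $u$. So it is a Laurent polynomial modulo each power of $p$. ∎

### 6.2. Making the formal group algebraic

The next lemma is an instance of Tougeron's implicit function argument.

**Lemma 6.4.** *Consider a $p$-typical formal group law over $\hat A$ whose parameter $v_1$ is a unit multiple of $u$. Given $m,j\ge1$, there is an $r$ with the following property. Every change of $(v_1,\dots,v_m)$ by elements of $u^r\hat A$ is produced by a change of coordinate congruent to the identity modulo $u^j$.*

*Proof.* Rescale the coordinate by $1+t_0$, and apply the strict $p$-typical change with parameters $t_1,\dots,t_m$. The resulting change in $(v_1,\dots,v_m)$ is a polynomial map $\Phi(t_0,\dots,t_m)$.

In the variables $t_1,\dots,t_m$, the Jacobian of $\Phi$ at $0$ is triangular with diagonal entries $\pm p$. In the variables $t_0,\dots,t_{m-1}$, it is triangular modulo $p$ with diagonal entries $\pm v_1^{p^i}$. So the ideal of maximal minors contains some power $u^a$, and $d\Phi(0)W=u^a$ for some matrix $W$.

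It follows that $\Phi(u^aWz)=u^{2a}(z+q(z))$, where $q$ has no constant or linear terms. The map $z\mapsto z+q(z)$ is a bijection of $u^j\hat A^m$. So we may take $r=2a+j$. ∎

*Proof of Theorem B.* Choose $u_i'$ as in Proposition 6.3, with $r$ large. By Lemma 6.4, we may change coordinate on the formal group so that its first $n$ parameters are $u_1',\dots,u_{n-1}',1$.

For $m=n+1,n+2,\dots$ in turn, use the lemma again to replace $v_m$ by a truncation in $u_1'$, keeping $v_1,\dots,v_{m-1}$ fixed. These changes of coordinate can be chosen to converge $u$-adically. In graded terms, we obtain an orientation of $\hat R$ whose formal group law is defined over the subring
$$\Lambda_*=\mathbb Z[v_1,\dots,v_{n-1},v_n^{\pm1}]^\wedge_p\subset\hat R_*$$
generated by the new $v_i$. The degree zero part $A$ of $\Lambda_*[v_1^{-1}]^\wedge_p$ is closed under $\theta$.

The formal group law provides an Igusa extension of $A$. Lemma 2.2 then gives $S_A\to L_{K(1)}\hat R$, with $\pi_*S_A=\Lambda_*[v_1^{-1}]^\wedge_p$. Inside $\pi_*L_{K(1)}\hat R$, the subgroups $\pi_*S_A$ and $\hat R_*$ have intersection $\Lambda_*$, and their sum is everything. So the pullback
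$$R=S_A\times_{L_{K(1)}\hat R}\hat R$$
has homotopy ring $\Lambda_*$.

The chosen orientation of $\hat R$ comes from $R$. Indeed, it differs from any orientation of $R$ by a strict isomorphism between formal group laws over $\Lambda_*$. The coefficients of such an isomorphism lie in $\Lambda_*[1/p]\cap\hat R_*=\Lambda_*$.

A strict change with parameter $t_m$ fixes $v_1,\dots,v_{m-1}$ and alters $v_m$ by $\pm pt_m$. We may therefore arrange that every $v_m$ lies in $\mathbb Z_{(p)}[v_1,\dots,v_{n-1},v_n^{\pm1}]$.

Finally, pull back $R\to R[1/p]$ along the map from the commutative algebra $\mathbb Q[v_1,\dots,v_{n-1},v_n^{\pm1}]$. The orientation descends by the same argument as before, and the result is a commutative form of $E(n)$. ∎
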